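\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\R{{\mathbb R}}
\def\E{{\mathcal E}}
\def\W{{\mathcal W}}
\def\T{{\mathcal T}}
\def\Rf{{\mathcal R}}
\def\Ci{{\mathcal C}}
\def\e{{\mathbf e}}
\def\eps{\varepsilon}
\def\jp#1{{\langle{#1}\rangle}}
\def\supp{\operatorname{supp}}

\title[Sharp $L^p$-regularity in smooth domains]
{Sharp $L^p$-regularity for the wave equation \\ in smooth domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 35L20; Secondary 35S30, 35B65, 37C83}
\keywords{Wave equation, $L^p$-estimates, Fourier integral operators, gliding rays}

\begin{document}

\begin{abstract}
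Strictly hyperbolic equations lose $(n-1)|1/p-1/2|$ derivatives in $L^p$, locally by the theorem of Seeger, Sogge and Stein, and globally on $\R^n$ by that of Ruzhansky and Sugimoto. We show that this order fails for boundary value problems, and we determine the order that replaces it. In every dimension $n\ge2$ there is a bounded convex domain with $C^\infty$ boundary in which the Dirichlet and Neumann wave equations lose exactly $n|1/p-1/2|$ derivatives, for all $1<p<\infty$ and at every small nonzero time. This is the loss given by the energy estimate, so it is the sharp order for the class of bounded smooth domains. As an application, Sogge's local smoothing estimates can fail in smooth convex domains.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

This paper is concerned with the $L^p$-boundedness of the wave propagators
\[
W(t)=e^{\pm itP},\quad \cos tP,\quad \sin tP\qquad (P=\sqrt{-\Delta}\,)
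\]
on a bounded domain $\Omega\subset\R^n$ with $C^\infty$ boundary. Throughout, $n\ge2$, the Laplacian carries the Dirichlet or the Neumann condition, and $W(t)$ is any one of these operators. With $\jp{P}=(1+P^2)^{1/2}$, the problem is to find the least $s$ for which $W(t)\jp{P}^{-s}$ is bounded on $L^p(\Omega)$.

When there is no boundary, the propagators are Fourier integral operators and the answer is well understood:
\begin{itemize}
\item on $\R^n$, the sharp order is $s=(n-1)|1/p-1/2|$ for $1<p<\infty$ (Miyachi \cite{Mi}, Peral \cite{Pe});
\item the same order suffices locally for all nondegenerate Fourier integral operators, hence on closed manifolds (Seeger, Sogge and Stein \cite{SSS});
\item the order $(n-1)/2$ gives local weak type $(1,1)$ (Tao \cite{Ta}).
\end{itemize}
Ruzhansky and Sugimoto showed that nothing more is lost at spatial infinity:

\begin{thm}[\cite{RS}]
Let $a(t,x,\xi)$ be a classical symbol of order one with real principal part, whose symbol estimates are uniform in $(t,x)\in[0,T]\times\R^n$. If $1<p<\infty$ and $(D_t+a(t,x,D_x))u=0$, then
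\[
\|u(t)\|_{L^p(\R^n)}\le C\|u(0)\|_{L^p_{(n-1)|1/p-1/2|}(\R^n)}\qquad(0\le t\le T).
\]
\end{thm}

The other basic obstruction to a global estimate is a boundary. Transversal reflections are still described by Fourier integral operators, so the question is about rays that are almost tangent to $\partial\Omega$. Smith and Sogge \cite{SS} proved that the order $(n-1)|1/p-1/2|$ also governs the Dirichlet problem outside a strictly convex obstacle, where such rays leave the boundary at once. Inside a convex domain they glide along it. Gliding rays are known to weaken the Strichartz and dispersive estimates, see Ivanovici \cite{Iv}, Ivanovici, Lebeau and Planchon \cite{ILP}, and \cite{ILLP,IS}. For the fixed time $L^p$-problem in a general smooth domain, we know of no earlier counterexample to the order $(n-1)|1/p-1/2|$, and of no bound better than the following elementary one.

\begin{prop}\label{Pr:energy}
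In every bounded smooth domain, $W(t)\jp{P}^{-s}$ is $L^p$-bounded, uniformly in $t$, if $1<p<\infty$ and $s\ge n|1/p-1/2|$.
\end{prop}

Indeed, for $p\ge2$ we have $L^p(\Omega)\subset L^2(\Omega)$, the operator $W(t)$ is a contraction on $L^2$, and $\jp{P}^{-s}$ maps $L^2(\Omega)$ into $H^s(\Omega)\subset L^p(\Omega)$. The case $p\le2$ is dual. Although this argument uses nothing about the propagation of waves, we prove that it is optimal.

\begin{thm}\label{main}
Let $n\ge2$ and $T>0$. There is a bounded convex domain $\Omega\subset\R^n$ with $C^\infty$ boundary such that, for both boundary conditions, every $0<|t|\le T$ and every $1<p<\infty$, the operator $W(t)\jp{P}^{-s}$ is $L^p(\Omega)$-bounded if and only if
\[
s\ge n\,|1/p-1/2|.
\]
\end{thm}

For estimates that are locally uniform in time, the same loss occurs in a smooth planar domain whose curvature is positive except at one point (Corollary \ref{Cor2}). We do not settle the case of everywhere positive curvature.

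\medskip
The idea is as follows. At frequency $\lambda$, the wave from a point source lives in the $\lambda^{-1}$-neighbourhood of its front. If the front has bounded area, this set has measure $O(\lambda^{-1})$, which accounts for the gain of \cite{SSS} over Proposition \ref{Pr:energy}. Our boundary contains a sequence of nearly flat blocks, each made of $M$ circular arcs meeting at rounded corners. Each arc multiplies the number of sheets of a gliding front by about $\Lambda=2M^{10}$. For $\lambda$ slightly larger than $\Lambda^M$, the sheets barely overlap and almost fill a set of measure $C^{-M}$. The smoothness of the boundary also costs only factors of the form $C^M$, and all such factors are $\lambda^{o(1)}$. The precise statement is in Section \ref{S2}. The proofs occupy Sections \ref{S3}--\ref{S5}, and Section \ref{S6} contains applications.

\medskip
Several ingredients have a history. Instability of billiards bounded by circular arcs goes back to Bunimovich \cite{Bu}, and Mather \cite{Ma} showed that a zero of the curvature destroys the caustics of a convex billiard. Sawtooth-type maps were used for nearly circular billiards by Borgonovi, Casati and Li \cite{BCL}, and reflections were treated as scattering operators by Doron and Smilansky \cite{DS}. We iterate WKB states along unstable curves as in Anantharaman \cite{An} and Nonnenmacher and Zworski \cite{NZ}. Lemma \ref{Lem:mass} is an inequality of Lasota--Yorke type \cite{LY}, and Lemma \ref{Lem:overlap} is C\'ordoba's $L^2$ argument \cite{Co}. No result of these papers is needed in the proofs.

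\section{Main results}\label{S2}

We first name the phenomenon behind Theorem \ref{main}: a wave that starts at the scale of one wavelength becomes almost bounded, up to an error that is small in $L^2$.

\begin{defn}
A sequence of times $t_i>0$ is \emph{delocalising} for $\Omega$ if, for either boundary condition and every $0<\eta<1/2$, there are $\lambda_i\to\infty$, $f_i\in C_0^\infty(\Omega)$ and $v_i\in L^\infty(\Omega)$ such that, as $i\to\infty$,
\begin{itemize}
\item[(A1)] $\|f_i\|_{L^2}\to1$, and $\|\nabla^mf_i\|_{L^p}\le\lambda_i^{m+n/2-n/p+o(1)}$ for $m\ge0$, $1\le p\le2$;
\item[(A2)] $\|e^{-it_iP}f_i-v_i\|_{L^2}\to0$ and $\|v_i\|_{L^\infty}\le\lambda_i^{\eta}$;
\item[(A3)] $(e^{it_iP}f_i,v_i)_{L^2}\to0$.
\end{itemize}
\end{defn}

\begin{thm}\label{Th:main}
{\rm(i)} For $n\ge2$ and $T>0$ there is a bounded smooth convex domain in $\R^n$ for which every constant sequence $t_i=t\in(0,T]$ is delocalising.

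{\rm(ii)} There is a bounded smooth convex domain in $\R^2$ whose curvature vanishes at exactly one point and which has a delocalising sequence $t_i\to0$.
\end{thm}

The necessity in Theorem \ref{main} follows in a stronger form. In particular, weak type $(1,1)$ fails for every $s<n/2$.

\begin{cor}\label{Cor1}
Let $\Omega$ be as in Theorem \ref{Th:main}{\rm(i)} and let $0<|t|\le T$. If $1\le p<2$ and $s<n(1/p-1/2)$, then $W(t)\jp{P}^{-s}$ is not bounded from $L^p(\Omega)$ to $L^{1,\infty}(\Omega)$.
\end{cor}

\begin{cor}\label{Cor2}
Let $\Omega$ be as in Theorem \ref{Th:main}{\rm(ii)}, let $1<p<\infty$ and $T>0$. The operators $W(t)\jp{P}^{-s}$, $0<t<T$, are uniformly $L^p(\Omega)$-bounded if and only if $s\ge2|1/p-1/2|$.
\end{cor}

\section{Construction of the domains and the rays}\label{S3}

\subsection{The domains}
To a large integer $M$ we attach the parameters
\begin{gather*}
\rho=M^{-3},\quad \eps=M^{-5},\quad \sigma=M^{-6},\quad N=M^{15},\quad R=2^M,\quad \theta=M^{-17}/R,\\
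\Lambda=2N\eps=2M^{10},\qquad D=\eps R\theta=M^{-22},\qquad \gamma=2\arcsin\frac{D}{2R}.
\end{gather*}
Here $R$ will be the radius of the arcs, $\gamma$ the angle at the corners, $\theta$ the grazing angle of the rays, and $N$ the approximate number of reflections on one arc.

Let $\omega(\alpha)=(\cos\alpha,\sin\alpha)$ and $\e(\alpha)=(\sin\alpha,-\cos\alpha)=-\omega'(\alpha)$. Put
\[
\alpha_j=2jN\theta,\qquad c_{-1}=(0,R),\qquad c_j=c_{j-1}-D\omega(\alpha_j)\qquad(0\le j\le M),
\]
and let $\Ci_j$ be the circle of radius $R$ centred at $c_j$. The circles $\Ci_{j-1}$ and $\Ci_j$ meet at the vertex
\[
V_j=c_{j-1}+R\e(\alpha_j-\gamma/2)=c_j+R\e(\alpha_j+\gamma/2).
\]
Since $R\alpha_M=2/M$, we have
\begin{equation}\label{centres}
c_j=(-(j+1)D,R)+O(1/R),\quad V_j=(R\alpha_j-(j+\tfrac12)D,0)+O(1/R).
\end{equation}
Join $V_j$ to $V_{j+1}$ by the short arc of $\Ci_j$, for $0\le j<M$. Attach a segment of length $1/M$ tangent to $\Ci_{-1}$ before $V_0$, and one of length $7/M$ tangent to $\Ci_M$ after $V_M$. This gives a convex curve whose tangent turns by $\gamma$ at each vertex.

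We round the corners. Fix an even $\Upsilon\in C^\infty(\R)$ with $\Upsilon(r)=|r|$ for $|r|\ge1$ and $\Upsilon''>0$ on $(-1,1)$. Over the axis through $V_j$ with direction $\omega(\alpha_j)$, and within distance $D/10$ of $V_j$, the curve is the graph of $\max(h_+,h_-)$. Here $h_\pm$ are smooth and convex, $h_\pm(0)=0$, and $\gamma/2\le h_+'-h_-'\le2\gamma$. Replace this function by
\[
\frac{h_++h_-}2+\delta\,\Upsilon\Big(\frac{h_+-h_-}{2\delta}\Big),\qquad \delta=\frac{\gamma D}{100}.
\]
This expression is convex and nondecreasing in $(h_+,h_-)$, and it changes the curve only within distance $D/20$ of $V_j$. We call the resulting smooth convex curve the \emph{$M$-block}. Its curvature is positive except on the two end segments, and the $m$-th derivative of the curvature is $O(M^{C_m}2^{-M})$ for every $m$.

Take $M_1$ large and $M_{i+1}=M_i^2$, and join the $M_i$-blocks one after another with matching tangents. The total length is finite, the total turning is small, and all derivatives of the curvature tend to zero at the endpoint.

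For part (i) of Theorem \ref{Th:main}, continue by a segment of length $T+1$, and close the curve to the boundary of a smooth bounded convex domain $\Omega_0\subset\R^2$. If $n=2$, let $\Omega=\Omega_0$. If $n\ge3$, write points as $X=(x,z)\in\R^2\times\R^{n-2}$ and let $\Omega=\{h_1(x)+h_2(z)<1\}$. Here $h_1,h_2\ge0$ are smooth, convex and proper, $\Omega_0=\{h_1<1\}$, and $h_2=0$ for $|z|\le1$. Then $\Omega$ is bounded, smooth and convex, and it agrees with $\Omega_0\times\R^{n-2}$ for $|z|\le1$. We fix $t\in(0,T]$.

For part (ii), add to the curvature a smooth bump that is positive on the closed straight piece between the curved parts of the $M_i$-block and the next block. We take it supported in that piece and the two adjacent rounded corners, with $C^{M_i}$-norm at most $2^{-M_i^2}$. Start the curve inside the first block and close it with positive curvature away from the limit point of the blocks. This defines $\Omega=\Omega_0$. In this case we put $T=1$ and $t=5/M$.

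From now on $M\to\infty$ along the sequence $M_i$, and we use the coordinates of the $M$-block. In both cases $4/M\le t\le T$ for large $M$, and:
\begin{itemize}
\item[(D1)] Between $V_j$ and $V_{j+1}$, the curve $\partial\Omega_0$ coincides with $\Ci_j$ except within distance $D/10$ of these vertices.
\item[(D2)] Within distance $3D$ of $V_j$, the curves $\partial\Omega_0$, $\Ci_{j-1}$, $\Ci_j$ are graphs of functions of size $O(D^2/R)$ over the axis through $V_j$ with direction $\omega(\alpha_j)$.
\item[(D3)] From distance $D/10$ after $V_M$ up to $x_1=t+1/M$, the curve $\partial\Omega_0$ is a graph over one of its tangent lines $L$, of a function whose derivatives of each order $m\ge0$ are $O(2^{-M^2/2})$. On bounded sets $L$ lies within $O(1/R)$ of the $x_1$-axis.
\end{itemize}

\subsection{Conventions}
Fix $0<\eta<1/2$ and define the frequency $\lambda$ by
\[
\lambda^{1-\eta}=\Lambda^M.
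\]
We write $A\lessapprox B$ if $A\le\lambda^{o(1)}B$ as $M\to\infty$. A function is \emph{tame} if its derivatives of each fixed order $m\ge0$ are $\lessapprox1$. A number is \emph{negligible} if it is $O(\lambda^{-K})$ for every $K$, and a function is negligible on a set if its derivatives of each order are negligible there. All bounds are uniform in the indices $j,w,\nu$ below, and $M$ is always taken large enough.

Since $\log\lambda$ is comparable to $M\log M$, we have $C^M\lessapprox1$ for every constant $C$. Hence $\rho,\eps,\sigma,N,R,\theta,\Lambda,D$ and their reciprocals are all $\lessapprox1$, while the function in (D3) is negligible.

Fix an even $\zeta\in C_0^\infty(-2,2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$. Let $\chi(y)$ and $\widetilde\chi(y)$ be even cut-offs, monotone for $y>0$, with $m$-th derivatives $O(\rho^{-m})$. The function $\chi$ falls from $1$ to $0$ on $[1-2\rho,1-\rho]$, and $\widetilde\chi$ does so on $[1+\rho,1+2\rho]$.

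\subsection{The rays}
Relative to $\Ci_j$, a line with direction $\omega(\alpha)$ is given by $(x-c_j)\cdot\e(\alpha)=\xi$. It meets $\Ci_j$ at the points $c_j+R\e(\alpha\pm\vartheta)$, where $\vartheta=\vartheta(\xi)=\arccos(\xi/R)$. A reflection maps $(\alpha,\xi)$ to $(\alpha+2\vartheta,\xi)$. We use the rescaled variables $y,q,\Theta$ defined by
\[
\alpha=\alpha_j+\theta y,\qquad \xi=R\cos\theta+D\theta q,\qquad \vartheta=\theta\,\Theta(q).
\]
Thus $\cos(\theta\Theta)=\cos\theta+\eps\theta^2q$, and for $|q|\le9M$ we obtain
\begin{equation}\label{Theta}
\Theta=1+o(\rho),\qquad \Theta'=-\eps(1+o(1)),\qquad \Theta^{(m)}=O(\eps^m)\quad(m\ge1).
\end{equation}

We define sets $\W_j$ of words of length $j$, for $0\le j\le M$. A word records the number of reflections on each arc. To $w\in\W_j$ we attach a graph $q_w(y)$, an amplitude $a_w(y)$ supported in $|y|\le1-\rho$, and a phase $S_w(\alpha)$. They are defined for $|y|\le2$, $\alpha=\alpha_j+\theta y$, and satisfy
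\begin{equation}\label{Sq}
S_w'(\alpha)=R\cos\theta+D\theta q_w(y).
\end{equation}
For the empty word put $S_\emptyset(0)=-D$ and
\[
q_\emptyset(y)=\frac{\sin\theta y}{\theta}+\zeta(y/\sigma)\,\frac{(\cos\theta y-1)\cos\theta}{\eps\theta^2},\qquad a_\emptyset(y)=\sigma^{-1/2}a(y/\sigma),
\]
where $a\in C_0^\infty(-1,1)$ has $L^2$-norm $1$. On the support of $a_\emptyset$ this is the phase of a point source:
\begin{equation}\label{source}
S_\emptyset(\alpha)=-(x_*-c_0)\cdot\omega(\alpha),\qquad x_*=(0,R-R\cos\theta).
\end{equation}
For $w\in\W_j$ and an integer $\nu\ge0$ let
\[
F_{w\nu}(y)=y+2\nu\,\Theta(q_w(y))-2N.
\]
This is the direction after $\nu$ reflections, in the variable $y$ of the next vertex. We put $w\nu\in\W_{j+1}$ if $F_{w\nu}([-1+\rho,1-\rho])$ meets $[-2,2]$. In that case let $\psi=\psi_{w\nu}$ be the inverse function of $F_{w\nu}$ on $[-2,2]$, and set
\begin{equation}\label{recursion}
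\begin{aligned}
&q_{w\nu}(y)=q_w(\psi(y))+\theta^{-1}\sin\theta y,\\
&\widetilde a_{w\nu}=i\,\mathfrak r_0^\nu\,|\psi'|^{1/2}\,a_w\circ\psi,\qquad a_{w\nu}=\chi\,\widetilde a_{w\nu},\\
&S_{w\nu}(\alpha')=S_w(\alpha)+2\nu R\sin\vartheta-D\cos\theta y.
\end{aligned}
\end{equation}
Here $\alpha=\alpha_j+\theta\psi(y)$, $\vartheta=\vartheta(S_w'(\alpha))$ and $\alpha'=\alpha_{j+1}+\theta y=\alpha+2\nu\vartheta$. The constant $\mathfrak r_0$ is $i$ for the Dirichlet condition and $-i$ for the Neumann condition. Since $d(S_w+2\nu R\sin\vartheta)=S_w'(\alpha)\,d\alpha'$, the relation \eqref{Sq} is preserved.

\begin{lem}\label{Lem:graphs}
The construction is well defined, and $|\psi_{w\nu}|\le1-\rho/2$. For $w\in\W_j$ we have $|q_w|\le3M$, $1/2\le q_w'\le2$ and
\begin{equation}\label{action}
S_w(\alpha)=R\alpha-(j+1)D+O(1/R).
\end{equation}
The functions $S_w$, $\Lambda^{j/2}a_w$ and $\Lambda^{j/2}\widetilde a_w$ are tame.
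\end{lem}

\begin{proof}
Fix $K\ge2$. We show by induction on $j$ that, for $M$ large depending only on $K$,
\begin{equation}\label{induction}
|q_w|\le2j+3,\qquad \tfrac12\le q_w'\le2,\qquad |q_w^{(m)}|\le\sigma^{1-m}\quad(2\le m\le K).
\end{equation}
This holds for $j=0$, because the second term of $q_\emptyset$ has $m$-th derivative $O(\sigma^{2-m}/\eps)=o(\sigma^{1-m})$.

Suppose that it holds for $w$, and let $w\nu\in\W_{j+1}$. By \eqref{Theta} we have $\nu=N(1+o(1))$, and therefore
\[
\Lambda/4\le-F_{w\nu}'\le4\Lambda,\qquad |F_{w\nu}^{(m)}|\le C_K\Lambda\sigma^{1-m}\quad(1\le m\le K).
\]
So $\psi$ exists on $[-2,2]$, and its values lie within $16/\Lambda\le\rho/2$ of $[-1+\rho,1-\rho]$. Applying the inverse function rule to $F_{w\nu}(\sigma\,\cdot)/(\Lambda\sigma)$, we get
\begin{equation}\label{psi}
|\psi^{(m)}|+|(q_w\circ\psi)^{(m)}|\le C_K\,\sigma(\Lambda\sigma)^{-m}=o(1)\quad(1\le m\le K),
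\end{equation}
with $C_K$ independent of $j$. This proves \eqref{induction} for $w\nu$.

By \eqref{psi}, the norm $\max_{m\le K}\sigma^m\sup|a^{(m)}|$ is multiplied by at most $C_K\Lambda^{-1/2}$ in passing from $a_w$ to $\widetilde a_{w\nu}$ or $a_{w\nu}$. Since $C_K^M\lessapprox1$, the assertion on the amplitudes follows. Finally, $S_\emptyset=R\alpha-D+O(R^{-2})$, and each step changes $S-R\alpha$ by
\[
2\nu R(\sin\vartheta-\vartheta)-D\cos\theta y=-D+O(R^{-2}).
\]
This gives \eqref{action}, and $S_w$ is tame by \eqref{Sq} and \eqref{induction}.
\end{proof}

The next bound involves no factor $C^M$. It will show that little mass hits the corners.

\begin{lem}\label{Lem:mass}
For $1\le j\le M$ we have $\sum_{w\in\W_j}\sup|\widetilde a_w|^2\le1$.
\end{lem}

\begin{proof}
For fixed $w$ and $y$, the numbers $F_{w\nu}(y)$ form a progression with step $2+o(\rho)$. At most one of them lies in $\supp\chi$, and at most three lie in $[-2,2]$. A change of variables and induction give $\sum_{\W_j}\int|a_w|^2\le1$ and, with $h_{w\nu}=|\widetilde a_{w\nu}|^2$,
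\[
\sum_{\W_{j+1}}\int_{-2}^2h_{w\nu}\le3.
\]
Let $H_j=\sum_{\W_j}\int|(|a_w|^2)'|$, so that $H_0\le C_0/\sigma$. Since $|\psi'|\le4/\Lambda$ and $|\psi''/\psi'|\le C/(\Lambda\sigma)$, we also have
\[
\sum_{\W_{j+1}}\int_{-2}^2|h_{w\nu}'|\le C\,(H_j+\sigma^{-1})/\Lambda.
\]
If $H_j\le C_0/\sigma$, the right side is $o(1)$. Then $\sum\sup h_{w\nu}\le3/4+o(1)\le1$. As $\chi^2$ has total variation $2$, it follows that $H_{j+1}\le2+o(1)\le C_0/\sigma$, which closes the induction.
\end{proof}

For $w,w'\in\W_j$ let $d(w,w')=\min_{|y|\le2}|q_w(y)-q_{w'}(y)|$.

\begin{lem}\label{Lem:sep}
Distinct words in $\W_j$ satisfy $d(w,w')\ge d_j:=\rho(5\Lambda)^{-j}$. Moreover,
\begin{equation}\label{count}
\#\W_j\lessapprox\Lambda^j,\qquad \sum_{w\ne w'}d(w,w')^{-1}\lessapprox\Lambda^{2j}.
\end{equation}
\end{lem}

\begin{proof}
We use induction. Let $w\nu\ne w'\nu'$ in $\W_{j+1}$, fix $y$, and put
\[
y_1=\psi_{w\nu}(y),\quad y_2=\psi_{w'\nu'}(y),\quad \delta=|q_{w\nu}(y)-q_{w'\nu'}(y)|=|q_w(y_1)-q_{w'}(y_2)|.
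\]
Then $y_1+2\nu\Theta(q_w(y_1))=y_2+2\nu'\Theta(q_{w'}(y_2))$. If $\nu=\nu'$, then $w\ne w'$ and $|y_1-y_2|\le2\Lambda\delta$ by \eqref{Theta}. Hence
\[
d_j\le|q_w(y_1)-q_{w'}(y_1)|\le\delta+2|y_1-y_2|\le5\Lambda\delta.
\]
If $\nu\ne\nu'$, then $2-\rho/2\le|y_1-y_2|+2\Lambda\delta\le2-\rho+2\Lambda\delta$, so $\delta\ge\rho/(4\Lambda)$. In both cases $\delta\ge d_{j+1}$.

The graphs $q_w$ are thus disjoint, hence totally ordered, and words that are $m$ places apart satisfy $d(w,w')\ge md_j$. Since $|q_w|\le3M$, this gives \eqref{count}.
\end{proof}

\begin{lem}\label{Lem:overlap}
Let $u_w$, $w\in\W_j$, be functions on a measure space that vanish outside sets $\T_w$. Suppose that
\begin{equation}\label{tubes}
|u_w|\lessapprox\lambda^{1/2}\Lambda^{-j/2},\qquad |\T_w\cap\T_{w'}|\lessapprox\frac{\lambda^{-2+\eta/2}}{d(w,w')}\quad(w\ne w').
\end{equation}
Let $E$ be the set of points lying in at least two of the $\T_w$. Then $\|\sum u_w\|_{L^2(E)}\le\lambda^{-\eta/5}$.
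\end{lem}

\begin{proof}
On $E$ the multiplicity $m=\sum1_{\T_w}$ satisfies $m^2\le2m(m-1)$. So, by \eqref{count},
\[
\Big\|\sum u_w\Big\|_{L^2(E)}^2\lessapprox\lambda\Lambda^{-j}\sum_{w\ne w'}|\T_w\cap\T_{w'}|\lessapprox\lambda^{-1+\eta/2}\Lambda^j\le\lambda^{-\eta/2}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{Th:main}}\label{S4}

\subsection{Two auxiliary lemmas}
We need the method of stationary phase in the following form.

\begin{lem}\label{Lem:sp}
Let $\Psi$ and $A$ be tame on a box $Q\subset\R^m$ with sides $\lessapprox1$. Assume that $\Psi$ is real and $\operatorname{dist}(\supp A,\partial Q)\gtrapprox1$. Let $I=\int e^{ik\Psi}A$, where $\lambda\le k\le2\lambda$.

{\rm(a)} If $|\nabla\Psi|\ge\lambda^{-1/4}$ on $\supp A$, then $I$ is negligible.

{\rm(b)} Suppose that all eigenvalues of $\pm\Psi''$ are $\gtrapprox1$ on $Q$. If $\Psi$ has no interior critical point, then $I$ is negligible. If $y_0$ is such a point, then $I=(2\pi/k)^{m/2}e^{ik\Psi(y_0)}A_1$, where
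\[
A_1=e^{\pm i\pi m/4}|\det\Psi''(y_0)|^{-1/2}A(y_0)+O(\lambda^{-1+o(1)}).
\]
The function $A_1$ is tame in $k/\lambda$ and in any parameters on which $\Psi$ and $A$ depend tamely.
\end{lem}

\begin{proof}
In (a), each integration by parts gains $\lambda^{-1/2+o(1)}$. In (b), convexity gives $|\nabla\Psi|\gtrapprox1$ on $\supp A$ if there is no interior critical point, and $|\nabla\Psi(y)|\gtrapprox|y-y_0|$ otherwise. In the latter case fix a small $\delta>0$ and substitute $y=y_0+\lambda^{-\delta}(\pm\Psi''(y_0))^{-1/2}y'$. By (a) we may cut off to $|y'|\le1$. Then $\lambda^{2\delta}(\Psi-\Psi(y_0))$ converges to $\pm|y'|^2/2$ in $C^\infty$. This remains so jointly in the parameters if they are rescaled by $\lambda^{-\delta}$. The usual expansion \cite[Section 7.7]{Ho} therefore applies uniformly, with large parameter $k\lambda^{-2\delta}$. As $\delta$ is arbitrary, (b) follows.
\end{proof}

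Let $Bu$ denote the boundary value or the normal derivative of $u$, according to the boundary condition. The running time is denoted by $\tau$, and $|\tau|\le T+1$.

\begin{lem}\label{Lem:approx}
Let $u(\tau,X)=\int e^{i(X\cdot\Xi-\tau|\Xi|)}h(\Xi)\,d\Xi$, where $h$ is supported in $\lambda\le|\Xi|\le3\lambda$ and $\|h\|_{L^1}\le\lambda^C$. Let $I$ be an interval, and suppose that $Bu$ is negligible on $\partial\Omega$ for $\tau$ within $D/20$ of $I$. Then:

{\rm(a)} $\|e^{-i(\tau'-\tau)P}u(\tau)-u(\tau')\|_{L^2(\Omega)}$ is negligible for $\tau,\tau'\in I$.

{\rm(b)} If at a time $\tau\in I$ the function $u$ is negligible in $\Omega$ outside a ball of radius $r$, and $0\le t'\le T$, then $e^{it'P}u(\tau)$ has negligible $L^2$-norm outside the concentric ball of radius $r+t'$.
\end{lem}

\begin{proof}
Write $\equiv$ for equality up to an error with negligible $L^2(\Omega)$-norm. Subtracting an extension of the boundary data, we obtain $\widetilde u$ with $B\widetilde u=0$ and $\widetilde u-u$ negligible. The function $g=(P-i\partial_\tau)\widetilde u$ has norm $O(\lambda^{C+1})$ and satisfies $(P+i\partial_\tau)g=(\partial_\tau^2-\Delta)\widetilde u\equiv0$. Hence $g(\tau+r)\equiv e^{irP}g(\tau)$ for $\tau\in I$ and $|r|\le D/20$.

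Fix $\phi_1\in C_0^\infty(0,\infty)$ equal to $1$ on $[1,3]$. By truncating an inverse Fourier transform, we find $\kappa$ supported in $|r|\le D/20$, with bounded $L^1$-norm, such that $\int\kappa(r)e^{-ir\mu}dr-\phi_1(\mu/\lambda)$ is negligible uniformly in $\mu\in\R$. Averaging in time against $\kappa$ changes $\widetilde u$ by a negligible function. Since $\|Pf\|_{L^2}=\|\nabla f\|_{L^2}$ on the domain of $P$, and $P\ge0$, we get
\[
g(\tau)\equiv\int\kappa(r)g(\tau+r)\,dr\equiv\phi_1(-P/\lambda)g(\tau)=0.
\]
Thus $\partial_\tau\widetilde u\equiv-iP\widetilde u$ on $I$, and (a) follows from Duhamel's formula. Also
\[
e^{it'P}u(\tau)\equiv\cos(t'P)u(\tau)-\frac{\sin t'P}{P}\,\partial_\tau u(\tau),
\]
so (b) follows from the finite speed of propagation.
\end{proof}

\subsection{Waves and reflections}
Let $b(\beta)=R^{(n-2)/2}b_0(R\beta)$, where $b_0\in C_0^\infty(\R^{n-2})$ has $L^2$-norm $1$. If $n=2$, the variables $z,\beta$ are omitted. For $g(k,\alpha)$ supported in $\lambda\le k\le2\lambda$ define the free wave
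\[
\E_jg(\tau,X)=(2\pi)^{-\frac n2}\iiint e^{ik[(x-c_j)\cdot\omega(\alpha)+z\cdot\beta-\tau\jp{\beta}]}\,\zeta(4\alpha)g(k,\alpha)b(\beta)k^{\frac{n-1}2}\,d\alpha\,d\beta\,dk.
\]
The substitution $\Xi=k(\omega(\alpha),\beta)$ has Jacobian $k^{n-1}$, so
\begin{equation}\label{Plancherel}
\|\E_jg(\tau)\|_{L^2(\R^n)}=\|\zeta(4\alpha)g\|_{L^2}.
\end{equation}
By the definition of the centres,
\begin{equation}\label{kick}
\E_jg=\E_{j+1}\big(e^{-ikD\cos(\alpha-\alpha_{j+1})}g\big).
\end{equation}
Fix $\phi\in C_0^\infty(1,2)$ with $L^2$-norm $1$. For $w\in\W_j$ and an amplitude $A(y)$, where $\alpha=\alpha_j+\theta y$, put
\[
g_w[A]=(\lambda\theta)^{-1/2}\phi(k/\lambda)A(y)e^{ikS_w(\alpha)},\qquad g_w=g_w[a_w],\qquad G_j=\sum_{w\in\W_j}g_w.
\]
Note that $\|g_w[A]\|_{L^2}=\|A\|_{L^2}$.

To describe a reflection, let $\varpi(r)=1$ in the Dirichlet case and $\varpi(r)=i\sin r$ in the Neumann case, so that $\varpi(-r)=\overline{\varpi(r)}$. For $|q|\le9M$ set
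\[
\mu(k,\xi)=\int e^{ik(R\sin r-\xi r)}\varpi(r)\zeta_1(r)\,dr,\qquad \zeta_1(r)=\zeta\big(4(r-\theta)/\theta\big).
\]
The phase is concave, with critical point $\vartheta(\xi)$ and critical value $\Phi(\xi)=R\sin\vartheta-\xi\vartheta$. We have $\Phi'=-\vartheta$. By Lemma \ref{Lem:sp},
\[
-\mu/\overline\mu=\mathfrak r\,e^{2ik\Phi},\qquad |\mathfrak r|=1,\qquad \mathfrak r=\mathfrak r_0+O(\lambda^{-1+o(1)}),
\]
and $\mathfrak r$ is tame in $(k/\lambda,\xi)$. For $0\le\nu\le2N$ let $\Rf_\nu$ be the Fourier multiplier in $\alpha$ that multiplies $e^{ik\xi\alpha}$ by $\zeta(\frac q{4M})(-\mu/\overline\mu)^\nu$:
\begin{equation}\label{Rnu}
\Rf_\nu g(k,\alpha')=\frac k{2\pi}\iint e^{ik[(\alpha'-\alpha)\xi+2\nu\Phi(\xi)]}\,\zeta\Big(\frac q{4M}\Big)\mathfrak r^\nu g(k,\alpha)\,d\alpha\,d\xi.
\end{equation}
Since $|q_w|\le3M$, integration by parts shows that $\Rf_0g_w-g_w$ is negligible.

Put $\tau_j=R\alpha_j-(j+\frac34)D$. By \eqref{centres} and the next lemma, this is a moment shortly before the wave passes $V_j$. The point $X$ always ranges in a fixed large ball containing $\overline\Omega$.

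\begin{lem}\label{Lem:loc}
Let $w\in\W_j$ and $0\le\nu\le2N$.

{\rm(a)} $\E_j\Rf_\nu g_w$ is negligible outside the ball $\mathcal B_\tau$ of radius $C/R$ centred at $(\tau,0,\dots,0)$.

{\rm(b)} If $|\tau-\tau_j|\le D$, then $\E_jg_w$ is negligible on the complement of $\Omega$, and $\E_j\Rf_\nu g_w$ is negligible on $\overline\Omega$ for $\nu\ge1$.

{\rm(c)} If $j<M$ and $\tau=\tau_{j+1}$, then $\E_j((1-\widetilde\chi)\Rf_\nu g_w)$ is negligible on $\overline\Omega$. Here $\widetilde\chi$ is evaluated at $(\alpha'-\alpha_{j+1})/\theta$.
\end{lem}

\begin{proof}
Up to a power of $\lambda$, each of these functions is an integral in $(k/\lambda,\alpha,\xi,\alpha',\beta)$ with a tame amplitude and the phase
\[
k\big[(x-c_j)\cdot\omega(\alpha')+z\cdot\beta-\tau\jp{\beta}+(\alpha'-\alpha)\xi+2\nu\Phi(\xi)+S_w(\alpha)\big].
\]
By Lemma \ref{Lem:sp}(a), it is negligible unless some point of the support satisfies, up to errors $O(\lambda^{-1/5})$,
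\begin{equation}\label{critical}
\begin{gathered}
\xi=S_w'(\alpha),\qquad \alpha'=\alpha+2\nu\vartheta,\qquad (x-c_j)\cdot\e(\alpha')=\xi,\\
z=\tau\beta/\jp{\beta},\qquad (x-c_j)\cdot\omega(\alpha')=\tau/\jp{\beta}-S_w(\alpha)-2\nu R\sin\vartheta.
\end{gathered}
\end{equation}
Then $\alpha'$, $z$ and $\xi-R$ are $O(1/R)$. By \eqref{action}, the last right side is $\tau-R\alpha'+(j+1)D+O(1/R)$. Together with \eqref{centres} this gives $x=(\tau,0)+O(1/R)$, which is (a).

Let $l=j$ in (b) and $l=j+1$ in (c). Then $|x-V_l|\le2D$. Write $x=c_j+|x-c_j|\e(\varphi)$, so that $|\varphi-\alpha_l|\le3\eps\theta$, and let $\alpha'=\alpha_l+\theta y'$. The third equation in \eqref{critical} reads
\[
|x-c_j|\cos(\varphi-\alpha')=R\cos\vartheta,\qquad \vartheta=\theta(1+o(\rho)).
\]
If $|y'|\le1-\rho/2$, it gives $|x-c_j|\le R-c\rho R\theta^2$. If $|y'|\ge1+\rho/2$, it gives $|x-c_j|\ge R+c\rho R\theta^2$. Since $D^2/R=\eps^2R\theta^2=o(\rho R\theta^2)$, property (D2) shows that $X\in\Omega$ in the first case and $X\notin\overline\Omega$ in the second.

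In (b) we have $y'=y+2\nu\Theta$ with $|y|\le1-\rho$. So the first case occurs for $\nu=0$ and the second for $\nu\ge1$. In (c) the cut-off forces the second case.
\end{proof}

We can now pass from one vertex to the next.

\begin{lem}\label{Lem:step}
Let $0\le j<M$. Then $U_j=\sum_{\nu=0}^{2N}\E_j\Rf_\nu G_j$ satisfies the hypotheses of Lemma \ref{Lem:approx} on $[\tau_j,\tau_{j+1}]$, and
\[
\big\|e^{-i(\tau_{j+1}-\tau_j)P}\,\E_jG_j(\tau_j)-\E_{j+1}G_{j+1}(\tau_{j+1})\big\|_{L^2(\Omega)}\le C\sqrt\rho.
\]
\end{lem}

\begin{proof}
By \eqref{count} all sums have at most $\lambda$ terms, so negligible errors can be added.

\emph{The boundary condition.} For $|\tau-\tau_j|\le D$, the function $BU_j$ is negligible by Lemma \ref{Lem:loc}(b). For $\tau_j+D\le\tau\le\tau_{j+1}+D/20$, Lemma \ref{Lem:loc}(a) and (D1) leave only the points with $|z|\le C/R$ and $x=c_j+R\e(\varphi)$, $\alpha_j\le\varphi\le\alpha_{j+1}$. There the angular integral in $B\E_jg$ is, up to a factor $k$ in the Neumann case,
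\[
\int e^{ikR\sin(\varphi-\alpha')}\varpi(\varphi-\alpha')\zeta(4\alpha')g(k,\alpha')\,d\alpha'.
\]
For $g=\Rf_\nu g_w$, the $\alpha'$-derivative of the phase is $k(\xi-R\cos(\varphi-\alpha'))$. Hence we may replace $\zeta(4\alpha')$ by $\zeta_1(\varphi-\alpha')+\zeta_1(\alpha'-\varphi)$ with a negligible error. The integral becomes $(K_++K_-)g(k,\varphi)$, where $K_+$ and $K_-$ are the multipliers with symbols $\mu$ and $\overline\mu$. By construction $K_+\Rf_\nu+K_-\Rf_{\nu+1}=0$, so the sum over $\nu$ telescopes to
\[
K_-\Rf_0g_w+K_+\Rf_{2N}g_w.
\]
As in \eqref{critical}, these two terms are negligible unless, respectively,
\[
\varphi=\alpha-\vartheta\le\alpha_j-\rho\theta/2,\qquad \varphi=\alpha+(4N+1)\vartheta\ge\alpha_{j+1}+N\theta,
\]
up to $O(\lambda^{-1/5})$. Neither is possible, so $BU_j$ is negligible.

\emph{The wave at the next vertex.} By Lemmas \ref{Lem:approx}(a) and \ref{Lem:loc}(b),(c), the function $e^{-i(\tau_{j+1}-\tau_j)P}\E_jG_j(\tau_j)$ equals
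\begin{equation}\label{arrival}
\E_j\Big(\sum_{w,\nu}\widetilde\chi\,\Rf_\nu g_w\Big)(\tau_{j+1})
\end{equation}
up to a negligible error in $L^2(\Omega)$. The terms with $w\nu\notin\W_{j+1}$ are negligible by Lemma \ref{Lem:sp}(a). For the other terms, the phase of \eqref{Rnu} with $g=g_w$ has the Hessian
\[
\begin{pmatrix}S_w''(\alpha)&-1\\-1&-2\nu\vartheta'(\xi)\end{pmatrix}
=\begin{pmatrix}Dq_w'&-1\\-1&(1+o(1))\Lambda/D\end{pmatrix}.
\]
It is positive definite, and its determinant at the critical point is $-F_{w\nu}'$. The critical value is $S_w(\alpha)+2\nu R\sin\vartheta$. So Lemma \ref{Lem:sp}(b) and \eqref{recursion} give
\[
\big\|e^{-ikD\cos(\alpha'-\alpha_{j+1})}\,\widetilde\chi\,\Rf_\nu g_w-g_{w\nu}[\widetilde\chi\,\widetilde a_{w\nu}]\big\|_{L^2}\lessapprox\lambda^{-1}\Lambda^{-j/2}.
\]
By \eqref{count}, the sum of these errors is $\lessapprox\lambda^{-1}\Lambda^{j/2}\le\lambda^{-1/2}$. In view of \eqref{Plancherel} and \eqref{kick}, the function \eqref{arrival} is therefore $\E_{j+1}(G_{j+1}+H)(\tau_{j+1})+o(\sqrt\rho)$ in $L^2$, where
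\[
H=\sum_{w\in\W_{j+1}}g_w[(\widetilde\chi-\chi)\widetilde a_w].
\]

\emph{The mass at the corner.} It remains to show that $\|H\|_{L^2}\le C\sqrt\rho$. After the unitary Fourier transform in $k$, the term of $H$ with index $w$ becomes
\[
(\lambda/\theta)^{1/2}\,\widehat\phi\big(\lambda(r-S_w(\alpha))\big)\,(\widetilde\chi-\chi)(y)\,\widetilde a_w(y).
\]
With a negligible error in $L^2$, we may restrict it to
\[
\T_w=\{(r,\alpha):|y|\le2,\ |r-S_w(\alpha)|\le\lambda^{-1+\eta/4}\}.
\]
The derivative of $S_w-S_{w'}$ has constant sign and modulus at least $D\theta\,d(w,w')$. So \eqref{tubes} holds for $\W_{j+1}$. Off the set $E$ of Lemma \ref{Lem:overlap} the terms have disjoint supports, and $\widetilde\chi-\chi$ is supported in a set of measure $8\rho$. Hence Lemmas \ref{Lem:mass} and \ref{Lem:overlap} give $\|H\|_{L^2}\le\sqrt{8\rho}+2\lambda^{-\eta/5}\le3\sqrt\rho$.
\end{proof}

\subsection{End of the proof}
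We verify (A1)--(A3).

\emph{The data.} By \eqref{source}, the function $\E_0G_0(0)$ is the translate to $X_*=(x_*,0)$ of the inverse Fourier transform of $\lambda^{-n/2}A(\Xi/\lambda)$, where $A$ is tame with bounded support. It has $L^2$-norm $1$, and for all $m$ and $K$,
\[
|\nabla^m\E_0G_0(0,X)|\lessapprox\lambda^{m+n/2}(1+\lambda|X-X_*|)^{-K}.
\]
By (D2), the point $X_*$ lies in $\Omega$ at distance at least $cR\theta^2\gtrapprox1$ from the boundary. Hence
\[
f=\zeta(\lambda^{1/2}|X-X_*|)\,\E_0G_0(0)
\]
belongs to $C_0^\infty(\Omega)$ and satisfies (A1). Since $\tau_0=-3D/4$, Lemmas \ref{Lem:approx}--\ref{Lem:step} give
\begin{equation}\label{start}
f=e^{i\tau_0P}U_0(\tau_0)+o(1)=e^{i\tau_0P}\E_0G_0(\tau_0)+o(1)\quad\text{in }L^2(\Omega).
\end{equation}
We apply Lemma \ref{Lem:step} $M$ times. The propagator is unitary and $M\sqrt\rho\to0$, so
\[
e^{-i\tau_MP}f=\E_MG_M(\tau_M)+o(1)\quad\text{in }L^2(\Omega).
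\]

\emph{The flat part.} Let $\iota$ be the reflection in the hyperplane $L\times\R^{n-2}$, and put
\[
U_M=\E_MG_M\mp(\E_MG_M)\circ\iota,
\]
with the minus sign in the Dirichlet case. By convexity, $\iota(\overline\Omega)$ does not meet $\Omega$. So for $|\tau-\tau_M|\le D$, Lemma \ref{Lem:loc}(b) shows that the second term is negligible on $\overline\Omega$ and that $BU_M$ is negligible. For $\tau_M+D\le\tau\le t+D/20$, the function $BU_M$ is negligible by Lemma \ref{Lem:loc}(a) and (D3), because $U_M$ satisfies the boundary condition exactly on the hyperplane. Lemma \ref{Lem:approx}(a) yields
\begin{equation}\label{final}
e^{-itP}f=U_M(t)+o(1)\quad\text{in }L^2(\Omega).
\end{equation}

\emph{The sheets of the front.} We show that, after restriction to thin sets $\T_w$, the functions $u_w=\E_Mg_w(t)$, $w\in\W_M$, satisfy \eqref{tubes}. They are negligible outside $\mathcal B_t$. For $x$ in the rectangle $Q=\{|x_1-t|\le1/M,\ |x_2|\le C/R\}$ and $\alpha$ in $I=[\alpha_M-2\theta,\alpha_M+2\theta]$, let
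\[
h_w(x,\alpha)=(x-c_M)\cdot\omega(\alpha)+S_w(\alpha).
\]
By \eqref{centres}, \eqref{action} and $t\ge4/M$, we have $h_w=x_1+O(1/R)$ and
\[
-\partial_\alpha^2h_w=x_1-\frac2M+o\Big(\frac1M\Big)\in\Big[\frac1{2M},\,T+1\Big].
\]
Thus $\ell_w(x)=\max_{\alpha\in I}h_w(x,\alpha)$ is attained at a unique point $\alpha_w(x)$. The function $\ell_w$ is $C^1$, with $\nabla\ell_w=\omega(\alpha_w)$. The phase $z\cdot\beta-t\jp{\beta}$ is also concave, with critical value $-\sqrt{t^2-|z|^2}$.

We apply Lemma \ref{Lem:sp}(b) in $(\alpha,\beta)$. If $\alpha_w(x)$ is an endpoint of $I$, then $u_w(X)$ is negligible. Otherwise
\[
u_w(X)=\lambda^{-1/2}\Lambda^{-M/2}\int e^{ik(\ell_w(x)-\sqrt{t^2-|z|^2})}A_{w,X}(k/\lambda)\,dk,
\]
with $A_{w,X}$ tame and supported in $(1,2)$. So $|u_w|\lessapprox\lambda^{1/2}\Lambda^{-M/2}=\lambda^{\eta/2}$, and the values of $u_w$ are negligible outside
\[
\T_w=\big\{X\in\mathcal B_t:\ \alpha_w(x)\in\operatorname{int}I,\ \big|\ell_w(x)-\sqrt{t^2-|z|^2}\big|\le\lambda^{-1+\eta/4}\big\}.
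\]

Let $w\ne w'$, say $q_{w'}>q_w$. Then $\partial_\alpha h_{w'}\ge\partial_\alpha h_w+D\theta\,d(w,w')$. It follows that $\alpha_{w'}\ge\alpha_w$ on $Q$, and $\alpha_{w'}-\alpha_w\gtrapprox d(w,w')$ wherever both maxima are interior. For $r=t+O(1/R)$, the level curve $\{\ell_w=r\}\cap Q$ is a graph over the whole interval $|x_2|\le C/R$. Along it,
\[
\frac{d\ell_{w'}}{dx_2}=\frac{\sin(\alpha_{w'}-\alpha_w)}{\cos\alpha_w}.
\]
This derivative is nonnegative, and it is $\gtrapprox d(w,w')$ at points of $\T_w\cap\T_{w'}$. For fixed $z$ and $r$, such points therefore occupy a set of $x_2$ of measure $\lessapprox\lambda^{-1+\eta/4}/d(w,w')$. Since $\partial_{x_1}\ell_w\ge1/2$, integration in $r$ and $z$ gives the second bound in \eqref{tubes}.

With $E$ as in Lemma \ref{Lem:overlap}, put
\[
v_0=\sum_{w\in\W_M}u_w1_{\T_w\setminus E},\qquad v=(v_0\mp v_0\circ\iota)|_\Omega.
\]
The terms of $v_0$ have disjoint supports, so $\|v\|_{L^\infty}\lessapprox\lambda^{\eta/2}$. By Lemma \ref{Lem:overlap} and \eqref{final}, we have $\|e^{-itP}f-v\|_{L^2}\to0$. This is (A2).

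\emph{The backward wave.} By \eqref{start} and Lemmas \ref{Lem:approx}(b) and \ref{Lem:loc}(a), the function $e^{itP}f$ is $o(1)$ in $L^2$ outside the ball of radius $t+\tau_0+O(1/R)$ centred at $(\tau_0,0,\dots,0)$. In this ball $x_1\le t-3D/2+O(1/R)$, whereas $x_1=t+O(1/R)$ on the support of $v$. Since $1/R=o(D)$, we obtain (A3). This proves both parts of Theorem \ref{Th:main}, with $t_i=5/M_i$ in part (ii). \qed

\section{Proof of Corollaries \ref{Cor1} and \ref{Cor2} and Theorem \ref{main}}\label{S5}

The heat semigroup is contractive on $L^p(\Omega)$. Hence $\jp{P}^{-s}$ is $L^p$-bounded for $s\ge0$, and the moment inequality
\[
\|\jp{P}^{2\delta}h\|_{L^p}\le C\|h\|_{L^p}^{1-\delta}\|(1-\Delta)h\|_{L^p}^{\delta}\qquad(0\le\delta\le1)
\]
holds for $h\in C_0^\infty(\Omega)$, see \cite[Section 2.6]{Pa}. Taking $h=(1-\Delta)^mf_i$ and using (A1), we get
\begin{equation}\label{Sob}
\|\jp{P}^sf_i\|_{L^p}\le\lambda_i^{s-n(1/p-1/2)+o(1)}\qquad(s\ge0,\ 1\le p\le2).
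\end{equation}

\begin{proof}[Proof of Corollary \ref{Cor1}]
By parity and complex conjugation we may assume that the time is positive and that $W(t)$ is not $e^{+itP}$. We may also increase $s$ so that $s\ge0$. Let $t_i$ be any delocalising sequence. By (A2) and (A3), we have $|(W(t_i)f_i,v_i)|\ge1/3$ for large $i$. Let $E_i=\{|W(t_i)f_i|>c\}$ with $c=|\Omega|^{-1/2}/12$. Splitting the inner product along $E_i$ gives
\[
\frac13\le c|\Omega|^{1/2}\|v_i\|_{L^2}+\|f_i\|_{L^2}\|v_i\|_{L^\infty}|E_i|^{1/2}\le\frac16+2\lambda_i^\eta|E_i|^{1/2}.
\]
Hence $\|W(t_i)f_i\|_{L^{1,\infty}}\ge c'\lambda_i^{-2\eta}$, and by \eqref{Sob},
\begin{equation}\label{blowup}
\|W(t_i)\jp{P}^{-s}\|_{L^p\to L^{1,\infty}}\ge\lambda_i^{n(1/p-1/2)-s-2\eta-o(1)}.
\end{equation}
The right side tends to infinity if $\eta$ is small enough. It remains to take $t_i=t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{Cor2}]
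The sufficiency is Proposition \ref{Pr:energy}. For $p<2$ the necessity follows from \eqref{blowup}, since $L^p(\Omega)\subset L^{1,\infty}(\Omega)$. For $p>2$ it follows by duality. Finally, $\jp{P}^{-n/6}$ maps $L^{3/2}$ to $L^2$. So $L^2$-boundedness with some $s<0$ would imply $L^{3/2}$-boundedness with $s+n/6$, which we have excluded.
\end{proof}

\section{Applications to hyperbolic equations}\label{S6}

We first consider averages in time. Sogge's local smoothing conjecture \cite{So} asserts that on $\R^n$, for $2<p<\infty$, the estimate
\begin{equation}\label{LS}
\Big(\int_0^T\|e^{itP}\jp{P}^{-s}h\|_{L^p}^p\,dt\Big)^{1/p}\le C\|h\|_{L^p}
\end{equation}
holds whenever $s>\max\{0,\,n(1/2-1/p)-1/2\}$. It was proved for $n=2$ by Guth, Wang and Zhang \cite{GWZ}, and on closed surfaces by Gao, Liu, Miao and Xi \cite{GLMX}. For $n=3$ see the recent preprint \cite{OA}.

In a bounded smooth domain, the Strichartz estimates of Blair, Smith and Sogge \cite{BSS} give \eqref{LS}, even with $\|h\|_{L^2}$ on the right, for $s=n(1/2-1/p)-1/p$ and $p_n\le p<\infty$, where $p_n=\max\{4,\,2(n+2)/(n-1)\}$. In our domains the $L^p$-norm of the data allows no improvement on this.

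\begin{thm}
Let $\Omega$ be either of the domains in Theorem \ref{Th:main}, and let $2<p<\infty$. If \eqref{LS} holds for some $T>0$, then
\[
s\ge n(1/2-1/p)-1/p.
\]
In particular, the conjectured Euclidean range fails for every $p>2+2/n$. For $p\ge p_n$ the displayed condition is necessary and sufficient.
\end{thm}

\begin{proof}
Testing on eigenfunctions shows that $s\ge0$. Take a delocalising sequence in $(0,T/2)$ and let $F_i(t)=(e^{itP}v_i,f_i)$. Then $F_i(t_i)\to1$ and
\[
|F_i'|\le\|v_i\|_{L^2}\|\nabla f_i\|_{L^2}\le\lambda_i^{1+o(1)}.
\]
By H\"older's inequality, \eqref{LS} and \eqref{Sob},
\[
\lambda_i^{-1/p-o(1)}\le\|F_i\|_{L^p(0,T)}\le C\|v_i\|_{L^p}\|\jp{P}^sf_i\|_{L^{p'}}\le\lambda_i^{\eta+s-n(1/2-1/p)+o(1)}.
\]
Let $i\to\infty$ and then $\eta\to0$. The sufficiency for $p\ge p_n$ is the quoted result of \cite{BSS}.
\end{proof}

Thus the planar $L^4$ estimate, which holds on closed surfaces with an arbitrarily small loss, loses at least $1/4$ of a derivative in a smooth convex domain with a single flat point.

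There is also a consequence for equations with rough coefficients and no boundary. The order $(n-1)|1/p-1/2|$ is known for $C^{1,1}$ coefficients in a range of $p$ (Hassell and Rozendaal \cite{HR}), and for Lipschitz coefficients with a special structure (Frey and Portal \cite{FP}). It does not extend to general Lipschitz metrics.

\begin{cor}
For $n\ge2$ there is a closed $n$-dimensional manifold with a Lipschitz Riemannian metric on which, for $0<|t|\le1$ and $1<p<\infty$, the operator $W(t)\jp{P}^{-s}$ is not $L^p$-bounded if $s<n|1/p-1/2|$.
\end{cor}

\begin{proof}
Glue two copies of the domain of Theorem \ref{main} along the boundary. In boundary normal coordinates the resulting metric is Lipschitz. Its Laplacian preserves the functions that are odd under the exchange of the two copies, and acts on them as the Dirichlet Laplacian of $\Omega$. The assertion now follows from Theorem \ref{main}.
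\end{proof}

\end{document}
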